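\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\g}{\mathfrak g}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\ba}{\mathbf a}
\newcommand{\ph}{\varphi}
\newcommand{\back}{\backslash}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\SO}{SO}
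\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\UU}{U}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\begin{document}

\title[Special cycles and Hodge classes]{Special cycles and Hodge classes on Shimura varieties with several indefinite places}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be the compact Shimura variety attached to a quadratic or hermitian space over a totally real field which has signature $(m,2)$, resp.\ $(m,1)$, at $d_+\ge2$ real places and is definite at the others. In the orthogonal case, we show that the cohomology of degree less than $m$ is generated by special cycles and Chern classes. In the unitary case with $d_+=2$, where $\dim S=2m$, we determine the N\'eron-Severi group. Either its rank is $2$ at every level, or its rank is unbounded, according to a simple condition on the CM field. In the second case, we prove that all Hodge classes of degree at most $m$ are polynomials in divisors on a congruence cover. The Hodge and Tate conjectures follow for cycles of dimension or codimension at most $m/2$, and so does the general Hodge conjecture in degrees at most $m$, under a further Galois condition.
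\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to find all algebraic cycles of small codimension, up to homological equivalence, on certain Shimura varieties of higher rank. Let $F$ be a totally real field of degree $d$, and fix $d_+$ with $2\le d_+<d$. We consider two cases.

{\bf Case O.} $V$ is a quadratic space over $F$ of signature $((m,2)^{d_+},(m+2,0)^{d-d_+})$, with $m\ge3$, and $G=\SO(V)$.

{\bf Case U.} $V$ is a hermitian space over a CM extension $E/F$ of signature $((m,1)^{d_+},(m+1,0)^{d-d_+})$, with $m\ge2$, and $G=\UU(V)$. We fix embeddings $\tau_1,\dots,\tau_{d_+}$ of $E$ in $\C$ over the indefinite places.

For $j\le d_+$, let $D_j$ be the space of oriented negative $2$-planes at the $j$th indefinite place, resp.\ the ball of negative lines in $V\otimes_{E,\tau_j}\C$. Let $D^+$ be a component of $D=\prod_jD_j$, and let $\Gamma\subset G(F)$ be a neat congruence subgroup preserving $D^+$. Then $S_\Gamma=\Gamma\back D^+$ is a smooth projective variety of dimension $md_+$. It carries the divisor classes $c_1,\dots,c_{d_+}$ of the duals of the tautological line bundles. It also carries a special cycle $Z(U)$, of codimension $nd_+$, for each totally positive subspace $U\subset V$ of dimension $n$.

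When $d_+=1$, there are special cycles of all codimensions, and much is known about them. Their generating series are modular in cohomology by Kudla and Millson \cite{KM}, and in many cases also in the Chow group; see the survey \cite{GT} and, for the unitary case, \cite{Raum}. Bergeron, Millson and Moeglin proved the Hodge conjecture for these varieties outside the middle third of the degrees, \cite{BMM1}, \cite{BMM2}; see \cite{BLMM} for the noncompact orthogonal case. Their geometric results all assume that there is only one indefinite place.

The case $d_+>1$ was taken up by Kudla \cite{K} and by Maeda \cite{Ma1}, \cite{Ma2}, who deduced modularity in the Chow group from the Bloch-Beilinson conjecture. Kudla stresses that the special cycles now skip codimensions, so that the relations among them have to live on subvarieties for which no construction is known. This raises two questions. Do the special cycles and the $c_j$ still account for all algebraic classes of small degree? If not, what fills the missing codimensions? In Case O the first question has a positive answer.

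\begin{theo}\label{thO}
In Case O, for $k<m$, the space $H^k(S_\Gamma,\Q)$ is spanned by the classes
$$c_1^{i_1}\cdots c_{d_+}^{i_{d_+}}\cdot[Z(U)]$$
of degree $k$. In particular it vanishes for odd $k<m$, and the Hodge and Tate conjectures hold for cycles of dimension or codimension less than $m/2$.
\end{theo}

Our main result is that Case U behaves quite differently. Suppose that $d_+=2$, so that the special cycles have even codimension. The subfield
\begin{equation}\label{E0}
E_0=\{\,x\in E\mid \tau_1(x)=\overline{\tau_2(x)}\,\}
\end{equation}
is either totally real or a CM field.

\begin{theo}\label{thU}
Consider Case U with $d_+=2$.

(i) If $E_0$ is totally real, then $S_\Gamma$ has Picard number $2$ for all $\Gamma$. If $E_0$ is a CM field, then the Picard number of $S_\Gamma$ is unbounded as $\Gamma$ varies.

(ii) Suppose that $E_0$ is a CM field. Then every Hodge class of degree at most $m$ on $S_\Gamma$ becomes a polynomial in divisor classes on some congruence cover. The Hodge and Tate conjectures hold for cycles on $S_\Gamma$ of dimension or codimension at most $m/2$.

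(iii) Suppose, in addition, that
\begin{equation}\label{star}
\begin{gathered}
\text{any two distinct embeddings $E\to\C$ which agree on $E_0$}\\
\text{form a pair $\{s\tau_1,s\bar\tau_2\}$, for some $s\in\Aut(\C)$.}
\end{gathered}
\end{equation}
Then Grothendieck's general Hodge conjecture holds for $H^k(S_\Gamma,\Q)$ when $k\le m$ or $k\ge3m$.
\end{theo}

Part (ii) applies over every totally real field of degree at least $3$ and for every pair of its places. It suffices that $E$ contain an imaginary quadratic field on which $\tau_1$ and $\tau_2$ differ. Condition \eqref{star} then holds if the Galois group of $F$ is doubly transitive. It also holds whenever $|E:E_0|\le3$.

For example, let $E=\Q(\zeta)$, $\zeta=e^{2\pi i/7}$, with $\tau_1(\zeta)=\zeta$ and $\tau_2(\zeta)=\zeta^3$. Then $E_0=\Q(\sqrt{-7})$ and all parts of the theorem apply, for every $m$. If $\tau_2$ is replaced by $\bar\tau_2$, the underlying real manifolds do not change, but $E_0=\Q$ and the Picard number drops to $2$.

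The idea of the proof is as follows. To each CM type $\Phi$ of $E$ we attach a space $H_\Phi$ of classes of degree $d_+$, given by theta series for $\UU(V)\times\UU(1)$. Together with the $c_j$, these generate the cohomology of degree at most $m$. Moreover, modulo the $c_j$, the product $H_{\Phi_1}\cdots H_{\Phi_r}$ depends only on the sum of the characteristic functions of the $\Phi_i$. This reflects the many ways of diagonalizing a skew-hermitian space. When $d_+=2$ and $\Phi$ is induced from $E_0$, all conjugates of $H_\Phi$ have type $(1,1)$, so that $H_\Phi$ is spanned by divisor classes with complex coefficients. Finally, a product which contributes Hodge classes can be rearranged so that all of its factors are of this kind.

The passage from cohomology classes to theta series follows the strategy of \cite{BMM1} and \cite{BMM2}, and we use their main automorphic theorem. The factorization of the Kudla-Millson cocycle, and the appeal to the Lefschetz $(1,1)$ theorem for classes which are not special, also come from \cite{BMM2}. There the additional divisors lie in the same degree as the special divisors. Here they lie below all special cycles, and they generate them. For $m=1$, our divisors correspond to the exotic Tate classes on Hilbert modular surfaces of Murty-Ramakrishnan \cite{MR} and Klingenberg \cite{Kl}. For $d_+=1$, the spaces $H_\Phi$ describe the Albanese variety, \cite{Liu}, and products of theta one-forms with matching sums of CM types are used in the recent work \cite{OAI} on CM abelian varieties.

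\begin{rem}
(i) We do not prove the modularity of the Chow group valued generating series for $d_+>1$, which is the main problem raised in \cite{K}. Our results concern homological equivalence. Under the Bloch-Beilinson conjecture, they describe the whole Chow group in the same codimensions, since the relevant intermediate Jacobians vanish.

(ii) Theorem~\ref{thO} doubles the range of vanishing of odd cohomology used in \cite{K}. Some improvement of that range was anticipated there.

(iii) The theorem of Bergeron, Millson and Moeglin, Theorem~\ref{BMM} below, rests on the endoscopic classification of \cite{Ar} and \cite{Mok}. Our results depend on that theory to the same extent as theirs.
\end{rem}

Here is an outline of the paper. Section~\ref{sVZ} lists the cohomological representations. Section~\ref{sFock} contains two lemmas about the Fock model. In Section~\ref{sTheta}, we show that theta series exhaust the cohomology of small degree, and we deduce Theorem~\ref{thO}. The spaces $H_\Phi$, their conjugates and their products are studied in Section~\ref{sCM}. Theorem~\ref{thU} is proved in Section~\ref{sHodge}.

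\section{Cohomology of small degree}\label{sVZ}

\subsection{The ad\`elic version}
Let $\A$ be the ring of ad\`eles of $F$. Let $K_\infty$ be a maximal compact subgroup of $G(F_\infty)$, with identity component $K_\infty^0$, and let $\g=\mathfrak k+\p$ be the complexified Lie algebra. For a neat compact open subgroup $K\subset G(\A_f)$, put
$$S_K=G(F)\back D\times G(\A_f)/K,\qquad H^k_\Q=\varinjlim_KH^k(S_K,\Q),\qquad H^k=H^k_\Q\otimes\C.$$
Every $S_\Gamma$ has a finite \'etale cover which is a component of some $S_K$. The group $\Aut(\C)$ acts on $H^k$ through the coefficients. This action commutes with $G(\A_f)$ and with cup products, and it passes to the quotient
$$\bar H^k=H^k\Big/\sum_jc_j\,H^{k-2}.$$
We will work in degrees $k\le k_0$, where
$$k_0=m-1\quad\text{in Case O},\qquad k_0=m\quad\text{in Case U}.$$

Since $G$ is anisotropic, the space $\cA$ of automorphic forms on $G(F)\back G(\A)$ is a direct sum of irreducible unitary $(\g,K_\infty)\times G(\A_f)$-modules. By Matsushima's formula, \cite{BW}, $H^k=H^k(\g,K_\infty^0;\cA)$. If $\cB\subset\cA$ is a sum of cohomological irreducible submodules, then its contribution is the space of harmonic forms
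$$H^k(\cB)=\Hom_{K^0_\infty}(\wedge^k\p,\cB).$$
We give $H^k$ the $L^2$ inner product on harmonic forms.

\subsection{The Vogan-Zuckerman list}\label{list}
Consider one factor $\SO_0(m,2)$ or $\UU(m,1)$. Its maximal compact subgroup is $K_+\times K_-=\SO(m)\times\SO(2)$, resp.\ $\UU(m)\times\UU(1)$. By \cite{VZ}, the irreducible unitary modules with nonzero cohomology are the $A_\q$, for $\theta$-stable parabolic subalgebras $\q=\mathfrak l+\mathfrak u$. The cohomology of $A_\q$ begins with a line in degree $R=\dim\mathfrak u\cap\p$. The minimal $K$-type of $A_\q$ has highest weight $2\rho(\mathfrak u\cap\p)$, and the highest weight of any other $K$-type is obtained by adding roots of $\mathfrak u\cap\p$ to it.

In Case U, the modules are the $A_{a,b}$, for $a,b\ge0$ and $R=a+b\le m$. The first class has Hodge type $(a,b)$, and all other classes are multiples of it by powers of the K\"ahler form. The minimal $K$-type has highest weight $(1^a,0^{m-a-b},(-1)^b)$ for $K_+$ and weight $b-a$ for $K_-$.

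In Case O, the noncompact roots are $\pm e_i\pm e_0$, together with $\pm e_0$ if $m$ is odd, and $\q$ is defined by a real vector $(x_0;x_1,\dots,x_{[m/2]})$; cf.\ Section 9 of \cite{K}. There are two types.

(I) If $x_0=0$ and exactly $n$ of the $x_i$ are nonzero, then $R=2n$. For $2n<m$ we obtain a single module $A_n$, whose minimal $K$-type has $K_+$-weight $(2^n,0,\dots,0)$. Its cohomology is that of a quadric of dimension $m-2n$, shifted by $(n,n)$. In degrees less than $m$, it consists of multiples of the first class by powers of the K\"ahler form.

(II) If $x_0\ne0$ and $|x_i|=|x_0|$ for exactly $\delta$ indices $i\ge1$, then $R=m-\delta\ge m/2$. The $K_+$-weight of the minimal $K$-type has entries $\pm1$ at these $\delta$ indices.

The description of the $K$-types gives the following, for $A=A_{a,b}$ or $A_n$:
\begin{equation}\label{low}
\text{every $K_+$-type of $A$ has a highest weight $\lambda$ with }\textstyle\sum_i|\lambda_i|\ge R.
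\end{equation}

If $\pi\subset\cA$ is irreducible and cohomological, its irreducible $(\g,K^0_\infty)$-submodules are conjugate under $K_\infty$. They are trivial at the definite places, and they determine integers $R_1,\dots,R_{d_+}$ at the indefinite places. We put $R(\pi)=\sum_jR_j$. We say that $\pi$ has {\it type} $A$ if all of these submodules are isomorphic to $A$.

\section{Some computations in the Fock model}\label{sFock}

\subsection{The Weil representation}
Fix a nontrivial character of $\A/F$. By a {\it pair of rank $r$} we mean a pair $(W,\chi)$ as follows. In Case O, $W$ is a symplectic space of dimension $2r$ over $F$, and $\chi$ is a quadratic character of $G(F)\back G(\A)$. In Case U, $W$ is a skew-hermitian space of dimension $r$ over $E$, and $\chi$ is a Hecke character of $E$ whose restriction to $\A^\times$ is $\epsilon_{E/F}^r$.

Let $G'(\A)$ be the metaplectic, resp.\ unitary, group of $W$. A pair determines a Weil representation $\omega_{W,\chi}$ of $G(\A)\times G'(\A)$ on a Schwartz space $\cS_\infty\otimes\cS_f$. In Case O, it is the usual one, twisted by $\chi$. In Case U, $\chi$ is the splitting character for $G$, and the choice of a splitting for $G'$ will play no role. In Case U we have, \cite{HKS},
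\begin{equation}\label{mult}
\omega_{W\oplus W',\chi\chi'}=\omega_{W,\chi}\otimes\omega_{W',\chi'}
\end{equation}
as representations of $G(\A)$, and the theta function of a tensor product is the product of the theta functions.

From now on we assume that $2r\le k_0$. Let $v$ be an indefinite place, and write $\g'$ for the complexified Lie algebra of $G'$ at $v$. We recall the Fock model $\cP=\cP_v$; see \cite{KV}, \cite{Howe}, \cite{KM} and Part 1 of \cite{BMM2}. It is a polynomial ring $\C[z,w]$, where $z=(z_{\alpha i})$, $1\le\alpha\le m$, $1\le i\le r$. Nonzero constants in the formulas are suppressed.

In Case O, $w=(w_{\beta i})$ with $\beta=1,2$. The groups $K_+$ and $K_-$ act on the columns of $z$ and $w$, and $\p$ acts by the operators
$$X_{\alpha\beta}=\sum_iz_{\alpha i}w_{\beta i}-\sum_i\frac{\partial^2}{\partial z_{\alpha i}\partial w_{\beta i}}.$$

In Case U, we view $V_v$ as a complex vector space by means of an embedding $\tau$ over $v$. Now $w=(w_i)$, and the indices $i$ are divided into blocks $I^+$ and $I^-$, whose sizes $a=a(\tau)$ and $b=b(\tau)$ give the signature of $W_v$. The span of the $i$th column of $z$ is the standard representation of $K_+$ for $i\in I^+$, and its dual for $i\in I^-$. The variable $w_i$ has $K_-$-weight $\mp1$ for $i\in I^\pm$. The action of $K_+\times K_-$ on $\cP$ is the resulting one, twisted by the character $(g,t)\mapsto\det(g)^e\,t^{e-a+b}$. Here the integer $e$ is given by
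\begin{equation}\label{e}
2e=a-b+l,\qquad \chi_v(x)=(\tau x/|\tau x|)^{l}.
\end{equation}
The holomorphic and antiholomorphic tangent spaces $\p^\pm$ act by
$$X^\pm_\alpha=\sum_{i\in I^\pm}z_{\alpha i}w_i-\sum_{i\in I^\mp}\frac{\partial^2}{\partial z_{\alpha i}\partial w_i}.$$
Replacing $\tau$ by $\bar\tau$ interchanges $a$ and $b$ and changes the sign of $e$.

In both cases, for each $K_+$-invariant quadratic polynomial $\rho(z)$, the algebra $\g'$ contains an operator $\rho(z)+\partial_\rho$, where $\partial_\rho$ is a constant coefficient differential operator in $w$. At a definite place the description is the same, with $K_+=G(F_v)$ and no variables $w$.

We call $(W,\chi)$ {\it normalized} if $e=0$ at all real places. In Case O, every pair is considered to be normalized.

\subsection{Two lemmas}
By \cite{KV}, the ring $\C[z]$ is spanned by the products of harmonic polynomials with polynomials in the $\rho$'s. In Case O, the harmonics are the sum of the products of the representations of $\SO(m)$ and $\GL_r$ with highest weight $\lambda$, as $\lambda$ runs over partitions with at most $r$ parts. In Case U, they are indexed in the same way by pairs of partitions with at most $a$ and $b$ parts, for the groups $\UU(m)$ and $\GL_a\times\GL_b$.

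\begin{lem}\label{weights}
(i) In Case O, the highest weight of a $K_+$-type in $\cP$ has at most $r$ nonzero entries.

(ii) In Case U, suppose that $v$ is indefinite, that $a'+b'\le m-r$, and that the minimal $K$-type of $A_{a',b'}$ occurs in $\cP$. Then $e=0$, $a'\le a$ and $b'\le b$.

(iii) In Case U, if $v$ is definite and the trivial representation occurs in $\cP$, then $e=0$.
\end{lem}

\begin{proof}
Part (i) is clear. In Case U, a highest weight for $K_+$ in $\cP$ has at most $a$ entries larger than $e$ and at most $b$ entries smaller than $e$. Since $r<m$, some entry equals $e$. This proves (iii), and it reduces (ii) to excluding $e=\pm1$.

If $e=1$, then $m-a'\le b$. Together with $a'+b'\le m-a-b$, this forces $a=b'=0$. All $K_-$-weights in $\cP$ are then positive, whereas the required weight is $-a'$. The case $e=-1$ is symmetric.
\end{proof}

Now suppose that the pair is normalized and that $v$ is indefinite. Put $A=A_r$ in Case O and $A=A_{a,b}$ in Case U. Let $\mu$ be the $K_+$-type of the minimal $K$-type of $A$, and let $\cP[\mu]$ be the corresponding isotypic subspace. The harmonic polynomials of type $\mu$ in $\C[z]$ form a single irreducible $K_+$-module $\cH$, homogeneous of degree $R$. It is generated by
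$$\Delta=\det\big(z_{2\alpha-1,i}+\sqrt{-1}\,z_{2\alpha,i}\big)_{\alpha,i\le r}^2,\quad\text{resp.}\quad
\Delta=\det(z_{\alpha i})_{\alpha\le a,\,i\in I^+}\,\det(z_{\alpha i})_{\alpha>m-b,\,i\in I^-}.$$
For $f\in\cH$, and for indices $i$, $j$ (in the same block, in Case U), we have
\begin{equation}\label{euler}
\sum_\alpha z_{\alpha j}\frac{\partial f}{\partial z_{\alpha i}}=\kappa\,\delta_{ij}\,f,
\end{equation}
where $\kappa=2$ in Case O and $\kappa=1$ in Case U. At a definite place, we take $A$ and $\mu$ to be trivial and $\cH=\C$.

The next lemma is a variant of the generation theorems of \cite{BMM1} and \cite{BMM2}, which go back to \cite{Howe}. We give a direct proof.

\begin{lem}\label{gen}
Let $\cN\subset\cP$ be the intersection of the kernels of all maps of Harish-Chandra modules $\cP\to A$. Then
$$\cP[\mu]\subset U(\g')\,\cH+\cN.$$
\end{lem}

\begin{proof}
The space $\cN$ is stable under $\p$ and $\g'$. By \eqref{low}, it contains every polynomial of degree less than $R$ in $z$. Take $f\in\cH$ and $q\in\C[w]$, so that $(\partial f/\partial z_{\alpha i})\,q\in\cN$. Apply $X_{\alpha\beta}$ to this element, or $X^\pm_\alpha$ if $i\in I^\pm$, and sum over $\alpha$. The second order terms lower the degree in $z$, and hence contribute an element of $\cN$. By \eqref{euler}, the remaining terms add up to $\kappa fw_{\beta i}q$, resp.\ $\kappa fw_iq$. Thus
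$$\cH\cdot\C[w]\subset\cH+\cN.$$
The space $\cP[\mu]$ is spanned by the products $pfq$, where $p$ is a monomial in the $\rho$'s. Since
$$\rho\,pfq=(\rho+\partial_\rho)(pfq)-pf\,\partial_\rho q,$$
the lemma follows by induction on the degree of $p$.
\end{proof}

\subsection{Cocycles}
We keep the assumption that the pair is normalized. At an indefinite place there is a closed element
$$\psi_v\in\Hom_{K_+\times K_-}(\wedge^R\p,\cP).$$
In Case O, it is the Kudla-Millson form, \cite{KM}, which in the Fock model is
$$\psi_v=\bigwedge_{i,\beta}\Big(\sum_\alpha z_{\alpha i}X^*_{\alpha\beta}\Big).$$
It transforms by a sign under the full maximal compact subgroup.

In Case U, first let $r=1$, with the index in $I^\pm$. Put $\psi_v(X^\pm_\alpha)=z_\alpha$ and $\psi_v(X^\mp_\alpha)=0$. The expression $X^\pm_\alpha z_\beta=z_\alpha z_\beta w$ is symmetric in $\alpha$ and $\beta$, and $X^\mp_\alpha z_\beta=0$. Hence $\psi_v$ is both closed and coclosed. For general $r$, diagonalize $W_v$ and let $\psi_v$ be the exterior product of these cocycles, as in \cite{BMM2}. It has Hodge type $(a,b)$.

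In Case O, evaluate $\psi_v$ on the vectors $X_{2\alpha-1,\beta}+\sqrt{-1}X_{2\alpha,\beta}$, for $\alpha\le r$ and $\beta=1,2$. In Case U, evaluate it on $X_1^+,\dots,X_a^+,X^-_{m-b+1},\dots,X_m^-$. The result is $\pm\Delta$. Therefore
\begin{equation}\label{image}
\cH\subset\psi_v(\wedge^R\p).
\end{equation}

\section{Theta classes}\label{sTheta}

\subsection{Exhaustion}
For a pair $(W,\chi)$, let $\Theta(W,\chi)$ be the space of all theta functions $g\mapsto\theta(g,1;\phi)$ on $G(F)\back G(\A)$, with $\phi\in\cS_\infty\otimes\cS_f$. It contains the functions $\theta(\cdot,h;\phi)$ for all $h\in G'(\A)$. We will use the following result; see Part 1 of \cite{BMM1} and Part 3 of \cite{BMM2}.

\begin{theo}[Bergeron-Millson-Moeglin]\label{BMM}
Let $\pi\subset\cA$ be irreducible. In Case O, suppose that its component at one indefinite place contains $A_r$, where $0<2r<m$ and $3r<m+1$. In Case U, suppose that this component is $A_{a,b}$, where $r=a+b>0$ and $3r+|a-b|<2(m+1)$. Then $\pi$ is a theta lift for some pair $(W,\chi)$ of rank at most $r$. In particular, $\pi$ is not orthogonal to $\Theta(W,\chi)$.
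\end{theo}

In contrast to the geometric results of those papers, this theorem makes no assumption on $V$ at the other real places. The component at the one place forces a large $\SL_2$-block in the global parameter of $\pi$. This produces a pole of a standard $L$-function, and the pole produces the theta lift. The components at the other places are then tightly constrained.

For a normalized pair, let $A(W)$ be the tensor product over the real places of the modules $A$ of Section~\ref{sFock}. Put $\cP_\infty=\otimes_v\cP_v$, a dense subspace of $\cS_\infty$.

\begin{prop}\label{class}
Let $\pi\subset\cA$ be irreducible and cohomological, with $0<R(\pi)\le k_0$. Then there is a normalized pair $(W,\chi)$ such that $\pi$ has type $A(W)$ and is not orthogonal to $\Theta(W,\chi)$. In particular, $R_1=\dots=R_{d_+}$.
\end{prop}

\begin{proof}
If some $R_j$ vanished, then $\pi$ would be a character by strong approximation, and $R(\pi)$ would be $0$. So the smallest of the $R_j$, say $R$, satisfies $0<2R\le k_0$. Since $d_+\ge2$, we also have
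\begin{equation}\label{Rj}
R\le R_j\le k_0-R\qquad\text{for all $j$.}
\end{equation}
In Case U, put $r=R$. In Case O, we have $R<m/2$, so that the corresponding component has type (I), and we put $r=R/2$. The inequalities of Theorem~\ref{BMM} hold, and we obtain a pair $(W,\chi)$ of rank $r'\le r$. Orthogonal projection of theta functions gives a nonzero, and hence surjective, map $\cP_\infty\otimes\cS_f\to\pi$. Thus every $K^0_\infty$-type of $\pi$ occurs in $\cP_\infty$.

In Case U, \eqref{Rj} gives $R_j\le m-r'$. By Lemma~\ref{weights}, the pair is normalized, and the $j$th component of $\pi$ is $A_{a',b'}$ with $a'\le a(\tau_j)$ and $b'\le b(\tau_j)$. As $a'+b'\ge r\ge r'$, these are equalities.

In Case O, by Lemma~\ref{weights}, a component of type (II) would have $R_j\ge m-r'$, contrary to \eqref{Rj}. A component $A_n$ has $n\le r'$ by the same lemma, and $n\ge r$ by \eqref{Rj}. Hence $n=r=r'$.
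\end{proof}

For $k\le k_0$, let $\cA_k$ be the sum of the irreducible cohomological $\pi\subset\cA$ with $R(\pi)=k$. By Proposition~\ref{class}, the K\"unneth formula and Section~\ref{list}, the classes of degree $k$ coming from the $\pi$ with $R(\pi)<k$ are precisely the elements of $\sum_jc_jH^{k-2}$. We may therefore identify
$$\bar H^k=H^k(\cA_k).$$
For each type $A$ occurring in $\cA_k$, the space $H^k(\g,K^0_\infty;A)$ is a line, and its Hodge types on the factors $D_j$ determine $A$. Consequently, a subspace of $\bar H^k$ which is graded by these Hodge types, and is stable under $G(\A_f)$ and $K_\infty/K_\infty^0$, has the form $H^k(\cB)$ for a submodule $\cB\subset\cA_k$.

Let $(W,\chi)$ be normalized. Let $\psi$ be the product of the $\psi_v$ at the indefinite places and of the constant polynomial $1$ at the definite places. For $h\in G'(\A)$ and $\ph\in\cS_f$, the theta series $\theta(\cdot,h;\psi\otimes\ph)$ is a closed form of degree $k=Rd_+$. Let
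$$T(W,\chi)\subset H^k$$
be the span of the classes of these forms, and let $\bar T(W,\chi)$ be its image in $\bar H^k$.

\begin{prop}\label{perp}
Suppose that $0<k\le k_0$.

(i) The orthogonal complement of $\bar T(W,\chi)$ in $\bar H^k$ is $H^k(\cA_k\cap\Theta(W,\chi)^\perp)$. In particular, $\bar T(W,\chi)$ depends only on the isomorphism class of the pair, and not on the diagonalization used to define $\psi$.

(ii) The spaces $\bar T(W,\chi)$ of degree $k$ span $\bar H^k$.
\end{prop}

\begin{proof}
The complement certainly contains $H^k(\cA_k\cap\Theta(W,\chi)^\perp)$. By the remarks above, it has the form $H^k(\cB)$. Suppose that some irreducible $\pi\subset\cB$ is not orthogonal to $\Theta(W,\chi)$. By Proposition~\ref{class} and Lemma~\ref{weights}, $\pi$ has type $A(W)$. For $h\in G'(\A)$ and $\ph\in\cS_f$, consider the map of $(\g,K_\infty^0)$-modules
$$\ell_{h,\ph}:\cP_\infty\longrightarrow\pi,\qquad p\longmapsto{\rm pr}_\pi\,\theta(\cdot,h;p\otimes\ph),$$
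where ${\rm pr}_\pi$ is the orthogonal projection. The images of these maps span $\pi$, so that one of them is nonzero on $\otimes_v\cP_v[\mu_v]$.

We claim that one of them is nonzero on $\otimes_v\cH_v$. If not, then differentiation with respect to $h$ shows that all of them vanish on $\otimes_vU(\g'_v)\cH_v$. They also vanish on any tensor with a factor in some $\cN_v$, since $\pi$ has type $A(W)$. By Lemma~\ref{gen}, they would then vanish on $\otimes_v\cP_v[\mu_v]$. This proves the claim.

For such $h$ and $\ph$, the harmonic form $\eta=\ell_{h,\ph}\circ\psi\in H^k(\pi)$ is nonzero, by \eqref{image}. But then
$$\big(\,\theta(\cdot,h;\psi\otimes\ph),\,\eta\,\big)=(\eta,\eta)\neq0,$$
contrary to the definition of $\cB$. This proves (i). By Proposition~\ref{class}, no nonzero submodule of $\cA_k$ is orthogonal to all of the $\Theta(W,\chi)$ in question, and this gives (ii).
\end{proof}

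\subsection{Proof of Theorem~\ref{thO}}
In Case O, the character $\chi$ is a locally constant function on $S_K$, for small $K$. By the theorem of Kudla and Millson \cite{KM}, stated for arbitrary $d_+$ in Section 5.3 of \cite{K}, the Fourier coefficients in $h$ of the class of the untwisted theta series are multiples of classes of weighted special cycles. These are linear combinations of the classes
$$[Z(U)]\cdot(c_1\cdots c_{d_+})^{r-\dim U}$$
on the components of $S_K$. Hence $T(W,\chi)$ lies in the span of such classes.

By Proposition~\ref{perp} (ii) and induction on $k$, the space $H^k$, for $k<m$, is spanned by the products of the $[Z(U)]$ with monomials in the $c_j$. These classes are rational. To return to $S_\Gamma$, push forward from a cover. The $c_j$ are compatible with pullback, and the image of a special cycle is a special cycle. This proves the first assertion. By the hard Lefschetz theorem, the cohomology in the complementary degrees is spanned by algebraic classes as well. \qed

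\section{CM types}\label{sCM}

In this section we are in Case U, with $2\le d_+\le m$. Let $\Sigma=\Hom(E,\C)$. A skew-hermitian space $W$ of dimension $r$ determines the function $\ba_W:\tau\mapsto a(\tau)$ on $\Sigma$. It satisfies
\begin{equation}\label{afun}
\ba(\tau)\in\Z_{\ge0},\qquad\ba(\tau)+\ba(\bar\tau)=r,
\end{equation}
and it is additive in $W$. Every function satisfying \eqref{afun} is a sum of the characteristic functions $1_\Phi$ of $r$ CM types, usually in many ways.

\subsection{Classes of degree $d_+$}
If $r=1$, then $\ba_W=1_\Phi$ for a CM type $\Phi$, which we call the type of $W$. All CM types occur, as one sees by scaling $W$ by elements of $F^\times$. Moreover, every $W$ belongs to a normalized pair. Indeed, we may multiply $\chi$ by $x\mapsto\nu(x/\bar x)$, where $\nu$ is an automorphic character of $\UU(1)$, and $\nu$ can have any infinity type. Put
$$H_\Phi=\sum T(W,\chi)\subset H^{d_+},$$
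where the sum runs over the normalized pairs of rank $1$ and type $\Phi$. The classes in $H_\Phi$ have Hodge type $(p,d_+-p)$, where
\begin{equation}\label{type}
p=\#\{\,j\mid\tau_j\in\Phi\,\}.
\end{equation}
Let $C\subset H^{d_+}$ be the span of the products of $H^0$ with monomials in the $c_j$. It is zero if $d_+$ is odd.

\begin{prop}\label{conj}
There is a decomposition
$$H^{d_+}=C\oplus\bigoplus_\Phi H_\Phi,$$
in which distinct summands have no irreducible $G(\A_f)$-constituent in common. Every $H_\Phi$ is nonzero, and
$$s(H_\Phi)=H_{s\Phi},\qquad s\in\Aut(\C).$$
\end{prop}

\begin{proof}
By Proposition~\ref{perp}, $\bar H^k=0$ for $0<k<d_+$, and the summands span $H^{d_+}$.

For a normalized pair of rank $1$ and type $\Phi$, put $\lambda=\chi\,|\cdot|_E^{-1/2}$. By \eqref{e}, this is an algebraic Hecke character with
$$\lambda_\infty(x)=\prod_{\tau\in\Phi}\tau(x)^{-1}.$$
Let $u$ be a finite place of $F$ which splits in $E$, and choose a prime $\mathfrak P$ over it, so that $G(F_u)=\GL_{m+1}(F_u)$. The local Weil representation is the action
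\begin{equation}\label{split}
\ph(x)\longmapsto\lambda_{\mathfrak P}(\det g)\,\ph(g^{-1}x)
\end{equation}
on the Schwartz space of $F_u^{m+1}$. Its irreducible quotients are constituents of representations unitarily induced from characters $(\chi_{\mathfrak P}\circ\det)\otimes\xi$ of $\GL_m\times\GL_1$. Now $T(W,\chi)$ is semisimple and is a sum of quotients of $\cS_f$. Hence, if $\pi_f$ is one of its constituents, then for almost all such $\mathfrak P$ the Satake parameter of $\pi_f$ contains the string
\begin{equation}\label{string}
\chi(\varpi_{\mathfrak P})\,q^{(m-1)/2},\ \ \chi(\varpi_{\mathfrak P})\,q^{(m-3)/2},\ \dots,\ \chi(\varpi_{\mathfrak P})\,q^{(1-m)/2},
\end{equation}
where $q$ is the norm of $\mathfrak P$.

The parameter has $m+1$ entries and $m\ge2$, so two such strings in it must overlap. Since $\chi$ is unitary, the parameter determines $\chi(\varpi_{\mathfrak P})$. The primes in question have density one in $E$. Thus $\pi_f$ determines $\chi$, and hence $\Phi$. The constituents of $C$ are unitary characters. The entries of their parameters have absolute values in $q^{m/2+\Z}$, so these parameters contain no string \eqref{string}. This proves the first assertion.

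By \eqref{split}, the local components at split places of the conjugate $s(\pi_f)\subset H^{d_+}$ are quotients of the same representations with $\lambda_{\mathfrak P}$ replaced by $s\circ\lambda_{\mathfrak P}$. These characters are the components of an algebraic Hecke character with infinity type $\prod_{\tau\in s\Phi}\tau^{-1}$. By the previous paragraph, $s(\pi_f)$ can only lie in $H_{s\Phi}$.

Finally, take a Schr\"odinger model attached to a rational polarization, and a rational point at which some component of $\psi$ does not vanish. If $\ph$ is the characteristic function of a small enough neighborhood of this point, then the form $\theta(\cdot,1;\psi\otimes\ph)$ is nonzero. It is closed and coclosed, so that its class is nonzero.
\end{proof}

\subsection{Products}

\begin{prop}\label{prod}
Let $\Phi_1,\dots,\Phi_r$ be CM types, with $0<rd_+\le m$. Then the image of $H_{\Phi_1}\cdots H_{\Phi_r}$ in $\bar H^{rd_+}$ depends only on $\ba=\sum_i1_{\Phi_i}$. It is equal to
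$$\bar H_\ba:=\sum\bar T(W,\chi),$$
where the sum runs over the normalized pairs with $\ba_W=\ba$.
\end{prop}

\begin{proof}
First note that $T(W,\chi)$ is spanned by the classes with $h=1$. Indeed, for fixed $\ph$, the class of $\theta(\cdot,h;\psi\otimes\ph)$ is a continuous function on $G'(F)\back G'(\A)$ with values in a finite dimensional space. The subset $G'(F)G'(\A_f)$ is dense, by real approximation, and the action of $G'(\A_f)$ can be absorbed in $\ph$.

Let $(W_i,\chi_i)$ be normalized pairs of rank $1$ and type $\Phi_i$. By \eqref{e}, the pair $(W,\chi)=(\oplus_iW_i,\prod_i\chi_i)$ is normalized. If we use this diagonalization to define $\psi$, then \eqref{mult} gives
$$T(W,\chi)=T(W_1,\chi_1)\cdots T(W_r,\chi_r).$$

By Proposition~\ref{perp} (i), it remains to show that every normalized pair $(W,\chi)$ with $\ba_W=\ba$ is isomorphic to one of this form, for the given types $\Phi_i$. Choose any normalized pairs $(W_i,\chi_i)$ of type $\Phi_i$, for $i<r$. Let $W_r$ be a line such that $\oplus_iW_i$ has the same discriminant as $W$. At a real place, the sign of the discriminant is determined by the signature, and so $W_r$ has type $\Phi_r$. The spaces $W$ and $\oplus_iW_i$ now have the same discriminant and the same signatures, so they are isomorphic by Landherr's theorem. Put $\chi_r=\chi\prod_{i<r}\chi_i^{-1}$. Then $(W_r,\chi_r)$ is normalized, by \eqref{e}.
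\end{proof}

Combining this with Proposition~\ref{perp} (ii), we obtain the following.

\begin{cor}\label{ring}
In degrees at most $m$, the ring $H^\bullet$ is generated by $H^0$, the classes $c_j$, and the spaces $H_\Phi$. If $0<k\le m$, then $\bar H^k=0$ unless $k=rd_+$, and $\bar H^{rd_+}=\sum_\ba\bar H_\ba$, where $\ba$ runs over the functions \eqref{afun}.
\end{cor}

\section{Hodge classes for two indefinite places}\label{sHodge}

We now assume that $d_+=2$ in Case U, and we prove Theorem~\ref{thU}.

Consider the equivalence relation on $\Sigma$ generated by the relations $s\tau_1\sim s\bar\tau_2$, for $s\in\Aut(\C)$. It is invariant under $\Aut(\C)$. By Galois theory, its classes are the fibers of the restriction to a subfield of $E$. This subfield consists of the $x$ for which $\tau(x)$ is constant on each class, so it is the field $E_0$ of \eqref{E0}.

For a function $\ba$ satisfying \eqref{afun} and for $s\in\Aut(\C)$, put
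\begin{equation}\label{ps}
p_s(\ba)=\ba(s\tau_1)+\ba(s\tau_2)=r+\ba(s\tau_1)-\ba(s\bar\tau_2).
\end{equation}
By \eqref{type} and Proposition~\ref{conj}, if $\ba=\sum_i1_{\Phi_i}$, then $s^{-1}(H_{\Phi_1}\cdots H_{\Phi_r})$ has Hodge type $(p_s(\ba),2r-p_s(\ba))$. Note that $p_s(\ba)=r$ for all $s$ if and only if $\ba(\tau)$ depends only on the restriction of $\tau$ to $E_0$.

\subsection{Divisors}
Let $\NS\subset H^2_\Q$ be the span of the divisor classes.

\begin{prop}\label{NS}
We have
$$\NS\otimes\C=c_1H^0\oplus c_2H^0\oplus\bigoplus_\Phi H_\Phi,$$
where $\Phi$ runs over the CM types of $E$ which are induced from $E_0$.
\end{prop}

\begin{proof}
By the Lefschetz $(1,1)$ theorem, $\NS\otimes\C$ is the largest $\Aut(\C)$-stable subspace of $H^{1,1}$. By Proposition~\ref{conj}, this is the sum of $C$ and of the $H_\Phi$ with $p_s(1_\Phi)=1$ for all $s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thU} (i)]
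If $E_0$ is totally real, no CM type is induced from it, and the classes $c_1$ and $c_2$ form a basis of $\NS(S_\Gamma)\otimes\Q$.

Otherwise, let $\pi_f$ be a constituent of some $H_\Phi\subset\NS\otimes\C$. Since $G(\A_f)$ is transitive on connected components, the restriction of $\pi_f$ to the tower of identity components is nonzero. By strong approximation, the restriction map is equivariant for $\SU(V)(\A_f)$. Suppose that its image were finite dimensional. Then $\SL_{m+1}(F_u)$ would act trivially on the image for every split place $u$, and the local component of $\pi_f$ at $u$ would be a unitary character. This is excluded by \eqref{string}.
\end{proof}

\subsection{The coniveau filtration}
For a polarizable rational Hodge structure $M$, let $N^jM$ be the largest sub-Hodge structure whose complexification lies in $F^j$. The functor $N^j$ is exact, because polarizable Hodge structures are semisimple. We apply it to $H^k_\Q$ level by level. The general Hodge conjecture asserts that the classes in $N^jH^k(S_\Gamma,\Q)$ are supported on a subvariety of codimension at least $j$. For $k=2j$, this is the Hodge conjecture.

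\begin{lem}\label{comb}
Suppose that $E_0$ is a CM field, that $0\le j\le r$, and that $\ba$ satisfies \eqref{afun} and $p_s(\ba)\ge j$ for all $s$. If $j<r$, assume \eqref{star}. Then $\ba=\sum_{i=1}^r1_{\Phi_i}$, where $\Phi_1,\dots,\Phi_j$ are induced from $E_0$.
\end{lem}

\begin{proof}
Apply the hypothesis to $s$ and to its composite with complex conjugation. This gives $|\ba(s\tau_1)-\ba(s\bar\tau_2)|\le r-j$ for all $s$. Hence the values of $\ba$ on a fiber of $\Sigma\to\Hom(E_0,\C)$ differ by at most $r-j$. For $j=r$, this follows from the description of the fibers above, and for $j<r$ it follows from \eqref{star}.

Choose one embedding $\sigma$ of $E_0$ from each conjugate pair, and put
$$t(\sigma)=\min\big(\,j,\ \min_{\tau\mid\sigma}\ba(\tau)\,\big),\qquad t(\bar\sigma)=j-t(\sigma).$$
Then $t$ is a sum of the characteristic functions of $j$ CM types of $E_0$. For $\tau$ over $\sigma$, we have $0\le\ba(\tau)-t(\sigma)\le r-j$. So $\ba-t$ satisfies \eqref{afun} with $r-j$ in place of $r$, and it is a sum of $r-j$ functions $1_\Phi$.
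\end{proof}

\begin{theo}\label{coniveau}
Suppose that $E_0$ is a CM field and that $2j\le k\le m$. If $2j<k$, assume \eqref{star}. Then
$$N^jH^k_\Q=\NS^j\cdot H^{k-2j}_\Q.$$
\end{theo}

\begin{proof}
The right side is contained in the left. We prove the reverse inclusion by induction on $j$, the case $j=0$ being trivial. By the exactness of $N^j$, the kernel of the map $N^jH^k_\Q\to\bar H^k$ is
$$c_1\,N^{j-1}H^{k-2}_\Q+c_2\,N^{j-1}H^{k-2}_\Q,$$
and this lies in the right side by induction. It remains to compare the complex spans of the images of the two sides in $\bar H^k$. By Corollary~\ref{ring}, we may assume that $k=2r$.

Let $P$ be the endomorphism of $\bar H^{2r}$ which acts by $p$ on the classes of type $(p,2r-p)$. The linear operator $sPs^{-1}$ acts on $\bar H_\ba$ by the scalar $p_s(\ba)$. Since the $\bar H_\ba$ span, these operators are simultaneously diagonalizable, and $s(F^j)$ is the sum of the eigenspaces of $sPs^{-1}$ with eigenvalue at least $j$. The image of $N^jH^k_\Q$ is rational and lies in $F^j$. It is therefore contained in
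$$\bigcap_s\,s(F^j\bar H^{2r})=\sum_{\substack{\ba\\ p_s(\ba)\ge j\text{ for all }s}}\bar H_\ba.$$
For each $\ba$ in this sum, take the decomposition of Lemma~\ref{comb}. By Proposition~\ref{prod}, $\bar H_\ba$ is the image of $H_{\Phi_1}\cdots H_{\Phi_r}$. By Proposition~\ref{NS}, the first $j$ factors lie in $\NS\otimes\C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thU} (ii) and (iii), Hodge conjectures]
By Theorem~\ref{coniveau}, a class in $N^jH^k(S_\Gamma,\Q)$ pulls back, on some congruence cover, to a sum of products of $j$ divisor classes with other classes. For $k=2j$ this is a polynomial in divisor classes. In general, such a sum is supported in codimension at least $j$. So is its pushforward, which is a nonzero multiple of the original class.

Multiplication by the $(2m-k)$th power of an ample class is an isomorphism of $N^jH^k(S_\Gamma,\Q)$ with $N^{j+2m-k}H^{4m-k}(S_\Gamma,\Q)$. It raises the codimension of the support by $2m-k$. This takes care of the degrees at least $3m$.
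\end{proof}

\subsection{Tate classes}
The varieties $S_K$ and their Hecke correspondences are defined over $\bar\Q\subset\C$. Fix a prime $\ell$ and an embedding $\iota:\bar\Q\to\bar\Q_\ell$, and identify the $\ell$-adic cohomology with $H^\bullet_\Q\otimes\bar\Q_\ell$. A Tate class of degree $2r$ is a class which, after the $r$th Tate twist, is fixed by an open subgroup of the Galois group. To finish the proof of Theorem~\ref{thU}, it suffices, by hard Lefschetz and the case of the Hodge conjecture just proved, to show the following. As in \cite{BMM2}, we use the Hodge-Tate decomposition.

\begin{prop}
For $2r\le m$, every Tate class of degree $2r$ is a $\bar\Q_\ell$-linear combination of Hodge classes.
\end{prop}

\begin{proof}
By Proposition~\ref{conj}, $H_\Phi$ is defined over $\bar\Q$ and is a sum of isotypic components for $G(\A_f)$. At any level $K$, the projection $e_\Phi$ of $H^2(S_K)$ onto $H_\Phi^K$ is therefore a $\bar\Q$-linear combination of Hecke correspondences. In particular, the image of $\iota(e_\Phi)$ is stable under an open subgroup of the Galois group.

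For $s\in\Aut(\C)$, consider the place of $\bar\Q$ given by $\iota\circ s$. The Hodge-Tate decomposition \cite{Fa} at this place commutes with correspondences and cup products. It identifies the action of $\iota(e_\Phi)$ with that of $s^{-1}(e_\Phi)$ on Hodge cohomology. Hence, after extension of scalars from $\bar\Q_\ell$ to its completion, the image of $\iota(e_\Phi)$ has the single Hodge-Tate weight $p_s(1_\Phi)$.

By Corollary~\ref{ring}, after shrinking $K$ we may assume that the given Tate class lies in the sum of the $\ell$-adic realizations of the spaces
$$c_1^{i_1}c_2^{i_2}\cdot H^0(S_K)\cdot H^K_{\Phi_1}\cdots H^K_{\Phi_n},\qquad i_1+i_2+n=r.$$
To such a space attach the function $s\mapsto i_1+i_2+\sum_ip_s(1_{\Phi_i})$. Its value at $s$ is both the Hodge type of the conjugate of the space by $s^{-1}$ and the Hodge-Tate weight at $\iota\circ s$. Grouping the spaces according to this function gives a direct sum, which is stable under an open subgroup of the Galois group. The components of a Tate class are Tate classes, and so they vanish unless the function is constant and equal to $r$. All conjugates of the remaining summand have type $(r,r)$. It therefore lies in the span of the Hodge classes.
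\end{proof}

\begin{rem}
If $E_0$ is totally real, the proof of Theorem~\ref{coniveau} shows that the Hodge classes in $\bar H^{2r}$ lie in the space $\bar H_\ba$ for the constant function $\ba=r/2$. When $W$ is split, $T(W,\chi)$ is spanned by classes of special cycles, by \cite{KM}. We do not know how to construct cycles for the other spaces $W$ with $\ba_W=r/2$. The same difficulty arises in Case U for $d_+\ge3$.
\end{rem}

\end{document}
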